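\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{trace}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\sft}{\mathsf{T}}

\title{Three-Query Locally Correctable Codes over the Reals\\ Have Superpolynomial Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Locally correctable codes allow each symbol of a corrupted codeword to be recovered from a few other symbols. A linear code of this kind with three queries is a list of $n$ vectors, each of which lies in the span of linearly many disjoint triples from the list. We consider the problem of bounding the dimension $d$ of such a list over the real or complex numbers. Exponential lower bounds on $n$ are available over small finite fields, but over the reals the best bound known to us is $d = O(n^{1/2-\epsilon})$ for a small constant $\epsilon$, due to Dvir, Saraf, and Wigderson. We prove that $d \leq \exp(O((\log n \log\log n)^{2/3}))$ over every field of characteristic zero. In particular, no three-query linear locally correctable code over such a field has polynomial length. Our argument composes decoding steps into chains and applies operator scaling after every step. The main ingredient is an incidence theorem for triples of subspaces, in which the weights used for scaling are chosen so that they satisfy a hypercontractive inequality. No assumption is placed on the decoding coefficients, and the method extends to codes whose symbols are vectors.
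\end{abstract}

\section{Introduction}\label{sec:intro}

A recurring theme in combinatorial geometry is that many local linear dependencies force a configuration to have small dimension. The Sylvester--Gallai theorem is the classical example: if every line through two points of a finite subset of $\R^d$ contains a third, then the points are collinear. Questions of the same type arise in coding theory. A code is \emph{locally correctable} if any symbol of a codeword can be recovered, with good probability, by reading a few symbols of a word in which a constant fraction of the entries have been corrupted. For a linear code, the columns of a generator matrix then satisfy many short linear dependencies \cite{KT,BDWY}, and an upper bound on the dimension of their span is a lower bound on the length of the code.

The difficulty over the real numbers is that the coefficients in these dependencies are unrestricted. Counting arguments that succeed over small finite fields have no finite set of coefficients to count. Euclidean arguments face a different obstacle, as the dependencies are unchanged by linear transformations that distort lengths and angles arbitrarily. An obstacle of the second kind appears in the work of Soh and Chandrasekaran \cite{SC} on learning semidefinite regularizers, where the data determine a linear map only up to composition with a rank-preserver. Their solution is to bring the map to a normal form by operator scaling \cite{Gur} in every iteration of an algorithm, and to carry out all estimates in that normal form. In this paper we also use operator scaling, within an iterative construction built from the decoder of a code.

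\subsection{From Two Queries to Three}\label{sec:problem}

We work with the standard geometric formulation \cite{BDWY,DSW}, extended to allow symbols in $\F^s$.

\begin{definition}\label{def:code}
Let $V_1,\dots,V_n$ be subspaces of a vector space over a field $\F$, each of dimension at most $s$, and let $\delta>0$. These subspaces form a \emph{$(\delta,s)$-code} if for every $i\in[n]$ there is a collection $M_i$ of at least $\delta n$ pairwise disjoint three-element subsets of $[n]$ such that
\[
V_i\subseteq V_a+V_b+V_c \qquad \text{for all } \{a,b,c\}\in M_i .
\]
The \emph{length} of the code is $n$ and its \emph{dimension} is $d=\dim(V_1+\dots+V_n)$.
\end{definition}

Repeated subspaces are allowed, and necessarily $n\geq3$ and $\delta\leq 1/3$. The case $s=1$ is that of a three-query linear locally correctable code.

If triples are replaced by pairs, then the dimension of such a code over $\C$ is bounded by a function of $\delta$ alone \cite{BDWY}. With three queries the situation has been much less clear. For fixed $\delta$, Woodruff proved that $d=O(\sqrt n)$ over every field \cite{Woo}. Dvir, Saraf, and Wigderson improved this over $\R$ to $d=O(n^{1/2-\epsilon})$ for a small absolute constant $\epsilon>0$ \cite{DSW}. To our knowledge that is the strongest previous bound in characteristic zero, and it leaves open whether there are real codes with $d\geq n^{c}$ for some constant $c>0$, that is, codes of polynomial length. We show that there are none. For $s=1$, $n \geq 16$, and any field of characteristic zero, we prove that
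\begin{equation}\label{eq:intro}
\log d\;\leq\; C(\log n\,\log\log n)^{2/3}+C\sqrt{\log n\,\log(1/\delta)},
\end{equation}
where $C$ is an absolute constant; see Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Thus $d=n^{o(1)}$ whenever $\delta=n^{-o(1)}$. Figure~\ref{fig:compare} compares this bound with earlier ones.

\begin{figure}[t]
\centering\small
\begin{tabular}{|c|c|c|}
\hline
\textbf{Field} & \textbf{Upper bound on $d$} & \textbf{Source}\\ \hline\hline
Arbitrary & $O(n^{1/2})$ & \cite{Woo}\\ \hline
Finite, of fixed size & $(\log n)^{O(1)}$ & \cite{KM}\\ \hline
$\R$ & $O(n^{1/2-\epsilon})$ & \cite{DSW}\\ \hline
Characteristic zero & $\exp\big(O((\log n\log\log n)^{2/3})\big)$ & This paper\\ \hline
\end{tabular}
\caption{Bounds for three-query linear locally correctable codes of length $n$, with $\delta$ fixed.}\label{fig:compare}
\end{figure}

\subsection{An Alternating Construction}\label{sec:overview}

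Take $s=1$ for this discussion. After one normalization, the lines $V_i$ are spread out, so that each is far from orthogonal to only about $n/d$ of the others. On the other hand, four dependent unit vectors cannot be nearly orthogonal. Hence a typical triple $\{a,b,c\}\in M_i$ contains two indices, say $b$ and $c$, whose lines are correlated.

We next decode $c$ in turn, and continue. After $r$ steps we have
\begin{equation}\label{eq:chain}
V_i\subseteq (V_{a_1}+\dots+V_{a_r})+(V_{b_1}+\dots+V_{b_r}+V_{c_r}).
\end{equation}
Each $i$ starts roughly $n^r$ such chains, and these have distinct \emph{labels} $(b_1,\dots,b_r,c_r)$. We obtain a contradiction for large $d$ by showing that fewer labels are available.

Suppose that the starting points of the chains with a given label span a space of dimension at most $D$. If we place a new step at the front of these chains, then the new index $b$ must be correlated with that space, which leaves only about $nD/d$ choices. The number of labels therefore grows by a factor much smaller than $n$. However, the starting points for a new label need not span a small space. We restore this property by splitting each label into pieces. The central result of the paper, Proposition~\ref{prop:rich}, shows that few pieces are needed on average, and its proof uses a new normalization for every piece. Alternating the two operations about $\log n/\log d$ times exhausts the supply of labels.

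\subsection{Related Work}\label{sec:related}

\subsubsection{Lower Bounds for Locally Correctable Codes}
The closest prior work is \cite{DSW}. The use of an isotropic position for a three-query code, and the resulting correlated pairs within triples, come from that paper; Proposition~\ref{prop:reduce} is a version of this step. The argument in \cite{DSW} then proceeds by clustering and random restriction. Chains of decoding steps were introduced by Kothari and Manohar \cite{KM} in their exponential lower bound over small fields, which was subsequently sharpened in \cite{AG,Yan}. We borrow the idea of chaining, and of separating the $a$'s from the $b$'s as in \eqref{eq:chain}, but we analyze the chains differently. The bounds in those papers deteriorate as the field grows and do not apply in characteristic zero. Dvir, Gopi, Gu, and Wigderson showed that arguments using only the combinatorics of spanning cannot improve on $\sqrt n$ by more than logarithmic factors \cite{DGGW}. We refer to \cite{Dvi} for a survey of the connections with incidence geometry.

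\subsubsection{Operator Scaling}
Operator scaling is due to Gurvits \cite{Gur}. Its specialization to vectors is the isotropic position of Barthe and Forster \cite{Bar,For}, and the version for subspaces belongs to the theory of Brascamp--Lieb inequalities \cite{BCCT,GGOW}. Scaling was used to prove Sylvester--Gallai type theorems in \cite{BDWY,DGOS}. The normal form in Proposition~\ref{prop:normalize} is a variant of these known results, and we include a proof for completeness. The algorithm in \cite{SC} also renormalizes within each round of an iteration; we do not invoke any theorem from that paper.

\subsubsection{Small-Set Expansion}
Arora, Barak, and Steurer showed that a graph whose small sets expand has few large eigenvalues \cite{ABS}, and the relation between such expansion and hypercontractivity is studied in \cite{BBH}. Barak, Raghavendra, and Steurer showed that on graphs with few large eigenvalues, correlation along edges implies global correlation \cite{BRS}. Lemma~\ref{lem:corr} combines these ideas. In our setting hypercontractivity is not a hypothesis on the code. It is obtained by maximizing a trilinear form.

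\subsection{Paper Outline}
Section~\ref{sec:normal} describes the normal form and its first consequence for codes. Section~\ref{sec:analysis} develops the alternating construction and contains the main theorem. Section~\ref{sec:discussion} discusses the questions that remain open. The proofs of the two analytic propositions appear in the appendix.

\paragraph{Notation} We write $[n]=\{1,\dots,n\}$, and logarithms are natural. The adjoint of $B$ is $B^*$, and $\preceq$ is the positive-semidefinite order. The orthogonal projection onto a subspace $E\subseteq\C^h$ is $P_E$. We denote the operator norm by $\|\cdot\|_{\mathrm{op}}$, the Frobenius norm by $\|\cdot\|_F$, and the Euclidean norm of a vector by $|\cdot|$. For a tuple $A=(a_1,\dots,a_r)$ we set $V_A=V_{a_1}+\dots+V_{a_r}$, with $V_A=\{0\}$ if $r=0$. All vector spaces are finite-dimensional.

\section{Normalizing an Arrangement of Subspaces}\label{sec:normal}

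In this section we select coordinates in which linear dependencies can be detected through inner products. We describe the normal form in Sections~\ref{sec:invariance} and~\ref{sec:scaling}, and we apply it to codes in Section~\ref{sec:codes}.

\subsection{Invariances}\label{sec:invariance}

Consider subspaces $U_x\subseteq\C^h$ with weights $\mu_x\geq0$. Let $B_x$ be a matrix whose columns form a basis of $U_x$, and let $\cl_x=[\,0\,|\cdots|\sqrt{\mu_x}B_x|\cdots|\,0\,]$, with one block of columns for each index. Inclusions among sums of the subspaces are preserved by the substitution $B_x\leftarrow N B_xN_x$, for invertible matrices $N$ and $N_x$. This substitution is a two-sided scaling of the tuple $(\cl_x)$. If the $N_x$'s are chosen so that the bases are orthonormal, then
\[
\sum_x\cl_x^*\cl_x=\bigoplus_x\mu_xI\qquad\text{and}\qquad\sum_x\cl_x\cl_x^*=\sum_x\mu_xP_{U_x}.
\]
The normalization in \cite{SC} requires both sums of this type to be multiples of the identity. For our purposes it suffices to bound the second sum from above. Even this is impossible if a small subspace carries too much weight. However, inclusions are also preserved under quotients, so such a subspace can be removed.

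\subsection{Normalizing via Operator Scaling}\label{sec:scaling}

The next result accomplishes both tasks, with no genericity assumption on the arrangement.

\begin{proposition}\label{prop:normalize}
Let $\{U_x\}$ be a finite family of subspaces of a complex vector space $V$, let $\mu_x\geq0$, and let $\lambda>0$. There exists a surjective linear map $N:V\to\C^h$, for some $h\geq0$, such that
\[
\dim\ker N\leq\frac1\lambda\sum_x\mu_x\dim U_x\qquad\text{and}\qquad\sum_x\mu_xP_{N(U_x)}\preceq2\lambda I .
\]
\end{proposition}

The proof appears in Appendix~\ref{apx:normalize}. In words, after discarding a subspace of controlled dimension we may assume that no direction is heavily represented.

\subsection{Consequences for Codes}\label{sec:codes}

We say that two subspaces of $\C^h$ are \emph{linked} if they contain unit vectors $u$ and $u'$, respectively, with $|\langle u,u'\rangle|\geq1/3$. Linked subspaces $E,E'$ are nonzero and satisfy $\tr(P_EP_{E'})=\|P_EP_{E'}\|_F^2\geq1/9$.

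\begin{proposition}\label{prop:reduce}
Suppose there is a $(\delta,s)$-code over $\C$ of length $n$ and dimension $d\geq72s/\delta$. Then there are subspaces $V_1,\dots,V_n\subseteq\C^h$ of dimension at most $s$ such that the following hold, with $\cn=\{i: V_i\neq\{0\}\}$:
\begin{enumerate}
\item $|\cn|\geq\delta n$.
\item Every subspace $E\subseteq\C^h$ is linked with $V_b$ for at most $36ns\dim(E)/d$ indices $b$.
\item For each $i\in\cn$ there is a collection $M_i^\star$ of at least $\delta n/2$ ordered triples $(a,b,c)$, pairwise disjoint as sets, such that $V_i\subseteq V_a+V_b+V_c$ and $V_b$ is linked with $V_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:normalize} to the subspaces of the code, with $V$ equal to their sum, unit weights, and $\lambda=2ns/d$. Let $V_1,\dots,V_n$ denote their images. These images form a $(\delta,s)$-code with the same collections $M_i$, and $\sum_bP_{V_b}\preceq(4ns/d)I$. As the kernel has dimension at most $d/2$, the set $\cn$ is nonempty. For $i\in\cn$ every triple in $M_i$ meets $\cn$, which gives the first assertion. The second follows from $\sum_b\tr(P_EP_{V_b})\leq(4ns/d)\dim E$.

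For the third, fix $i\in\cn$ and a unit vector $w\in V_i$. Discard each triple of $M_i$ that contains an index whose subspace is linked with $\mathrm{span}(w)$. As the triples are disjoint, at most $36ns/d\leq\delta n/2$ are discarded. For a remaining triple write $w=u_a+u_b+u_c$ with $u_a\in V_a$, $u_b\in V_b$, $u_c\in V_c$. The nonzero vectors among $w,u_a,u_b,u_c$ are dependent. After they are scaled to unit norm, their Gram matrix is singular and has order at most four, so by diagonal dominance it has an off-diagonal entry of modulus at least $1/3$. This entry does not involve $w$. Hence two of $V_a,V_b,V_c$ are linked, and we order the triple so that these two come last.
\end{proof}

\section{Bounding the Dimension}\label{sec:analysis}

This section contains the main result. Section~\ref{sec:setup} introduces the objects that record chains, and Section~\ref{sec:approach} describes the two operations that we perform on them. The main theorem is stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proof}.

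\subsection{Theoretical Setup}\label{sec:setup}

Throughout Sections~\ref{sec:setup} and~\ref{sec:approach} we fix $V_1,\dots,V_n$, $\cn$, and $M_i^\star$ as in Proposition~\ref{prop:reduce}; the letter $d$ continues to denote the dimension of the original code. We also fix an integer $R\geq1$, the number of rounds, and we set
\begin{equation}\label{eq:D}
D=\big(50s(R+1)\big)^{4+R(R+1)\log((R+1)\log n)},\qquad m_r=(\delta n/8)^r .
\end{equation}

\begin{definition}
A \emph{bundle of order $r$} is a nonempty set $\Pi\subseteq\cn\times[n]^r$, together with a subspace $U_\Pi$ of dimension at most $(r+1)s$, such that no two pairs in $\Pi$ have the same first entry and
\[
V_i\subseteq V_A+U_\Pi\qquad\text{for all }(i,A)\in\Pi .
\]
The bundle is \emph{thin} if the subspace $E_\Pi=\sum_{(i,A)\in\Pi}V_i$ has dimension at most $D$.
\end{definition}

The chains in \eqref{eq:chain} with a fixed label form a bundle, as does any nonempty subset of them. A \emph{family of order $r$} is a collection of bundles of order $r$ that are pairwise disjoint as subsets of $\cn\times[n]^r$. The \emph{degree} of $i\in\cn$ in a family is the number of bundles containing a pair with first entry $i$; this is also the number of such pairs in the union of the family. A family of order $r$ is \emph{ample} if fewer than $\delta n/4$ indices of $\cn$ have degree less than $m_r$.

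\subsection{An Approach for Proving a Dimension Bound}\label{sec:approach}

As $|\cn|\geq\delta n$, an ample family of order $r$ has at least $m_r$ bundles. Our strategy is to construct ample families whose size grows more slowly than $m_r$ if $d$ is large. The first step of each round places a new triple at the front of every chain.

\begin{proposition}\label{prop:extend}
Let $\cf$ be an ample family of thin bundles of order $r$. There exists a family $\ce$ of order $r+1$, in which every $i\in\cn$ has degree at least $2m_{r+1}$, such that
\[
|\ce|\leq\frac{36nsD}{d}\,|\cf| .
\]
\end{proposition}

\begin{proof}
For $\Pi\in\cf$ and $b\in[n]$ define $U_{\Pi^b}=U_\Pi+V_b$ and
\[
\Pi^b=\big\{(i,(a,A))\;:\; i\in\cn,\text{ and }(a,b,c)\in M_i^\star\text{ and }(c,A)\in\Pi\text{ for some }c\big\}.
\]
Let $\ce$ consist of the nonempty sets $\Pi^b$.

Each of these is a bundle. Indeed, $i$ and $b$ determine at most one triple of $M_i^\star$, and its last entry $c$ determines at most one pair of $\Pi$. Moreover $V_i\subseteq V_a+V_b+V_c\subseteq V_a+V_A+U_{\Pi^b}$. These bundles are pairwise disjoint, because $i$ and $a$ determine $b$ and $c$, after which $(c,A)$ determines $\Pi$.

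If $\Pi^b$ is nonempty, then $V_b$ is linked with some $V_c\subseteq E_\Pi$, and hence with $E_\Pi$. As $\dim E_\Pi\leq D$, Proposition~\ref{prop:reduce} leaves at most $36nsD/d$ choices of $b$ for each $\Pi$.

Finally, fix $i\in\cn$. The last entries of the triples in $M_i^\star$ are distinct elements of $\cn$. As $\cf$ is ample, at least $\delta n/4$ of them have degree at least $m_r$ in $\cf$. The degree of $i$ in $\ce$ is therefore at least $(\delta n/4)m_r=2m_{r+1}$.
\end{proof}

The bundles in $\ce$ need not be thin. The second step of each round repairs this, based on the following incidence theorem. Its statement does not refer to codes.

\begin{proposition}\label{prop:rich}
Let $X_1,X_2,X_3$ be disjoint sets, each with at most $L$ elements, where $L\geq3$. To each element $x$ of these sets attach a subspace $U_x$ of a complex vector space, with $\dim U_x\leq\sigma$ for a fixed $\sigma\geq1$. Let $\Omega\subseteq X_1\times X_2\times X_3$ be a nonempty set such that $(i)$ $U_{x_1}\subseteq U_{x_2}+U_{x_3}$ for every $(x_1,x_2,x_3)\in\Omega$, and $(ii)$ no two elements of $\Omega$ agree in both of their first two coordinates. Fix $0<\gamma<1$. Then there exist $z\in X_3$ and a subspace $W$ with
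\[
\dim W\leq(50\sigma)^{4+(\log\log L)/\gamma}
\]
such that
\[
\big|\{(x_1,x_2,x_3)\in\Omega\;:\;x_3=z,\ U_{x_1}\subseteq W\}\big|\;\geq\;\frac{|\Omega|^2}{4\,(|X_1||X_2||X_3|)^{1+\gamma}} .
\]
\end{proposition}

The proof appears in Appendix~\ref{apx:rich}, and it has two elements. First, we reweight $\Omega$ using the maximizer of a trilinear form, so that every pair of coordinates is hypercontractive. Second, we normalize the subspaces with respect to these weights. Hypercontractivity then forces the three subspaces in a typical triple to be nearly orthogonal. This is compatible with $(i)$ only if $U_{x_1}$ typically lies in the kernel of the normalizing map, and that kernel is the subspace $W$.

To interpret the bound, suppose that $\Omega$ projects onto a large fraction of $X_1\times X_2$. Then the right-hand side is not much smaller than $|\Omega|/|X_3|$, which is the average number of triples with a given third coordinate. Thus thinness costs little in our application.

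\begin{proposition}\label{prop:split}
Let $1\leq r\leq R$, and let $\ce$ be a family of order $r$ in which every $i\in\cn$ has degree at least $2m_r$. There exists an ample family $\cf$ of thin bundles of order $r$ such that
\[
|\cf|\leq n^{2/R}\,(8/\delta)^{2r+2}\,|\ce| .
\]
\end{proposition}

\begin{proof}
Take $X_1=\cn$, $X_2=[n]^r$, and $X_3=\ce$, with the subspaces $V_i$, $V_A$, and $U_\Pi$ attached to their elements. Start with $\Omega=\{(i,A,\Pi):\Pi\in\ce,\ (i,A)\in\Pi\}$. As the bundles are disjoint and nonempty, we have $|\ce|\leq|\Omega|\leq n^{r+1}$. Every nonempty subset of $\Omega$ satisfies the hypotheses of Proposition~\ref{prop:rich} with
\[
\sigma=(R+1)s,\qquad L=n^{R+1},\qquad\gamma=\frac1{R(R+1)},
\]
and for these values the bound on $\dim W$ equals $D$.

As long as $|\Omega|\geq(\delta n/4)m_r=2(\delta n/8)^{r+1}$, Proposition~\ref{prop:rich} supplies a subset $\Pi'$ of some $\Pi\in\ce$, consisting of pairs still in $\Omega$, such that $\dim E_{\Pi'}\leq D$ and
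\[
|\Pi'|\geq\frac{(\delta n/8)^{2r+2}}{(n^{r+1}|\ce|)^{1+\gamma}} .
\]
With $U_{\Pi'}=U_\Pi$ this is a thin bundle. We add it to $\cf$, delete its pairs from $\Omega$, and repeat. The bundles obtained in this way are disjoint subsets of a set of size at most $n^{r+1}$. Hence
\[
|\cf|\leq(8/\delta)^{2r+2}\,|\ce|\,(n^{r+1}|\ce|)^\gamma\leq(8/\delta)^{2r+2}\,|\ce|\,n^{2\gamma(R+1)},
\]
which is the stated bound. When the process stops, fewer than $(\delta n/4)m_r$ pairs remain. Thus fewer than $\delta n/4$ indices occur in $m_r$ or more of the remaining pairs. Every other index of $\cn$ has degree at least $m_r$ in $\cf$, so $\cf$ is ample.
\end{proof}

\subsection{Main Result}\label{sec:main}

Combining the two steps gives the following bound.

\begin{theorem}\label{thm:main}
Consider a $(\delta,s)$-code of length $n$ and dimension $d$ over a field of characteristic zero. For every integer $R\geq1$,
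\[
d\;\leq\;36\,s\,D\,n^{3/R}\,(8/\delta)^{2R+3},
\]
where $D$ is defined in \eqref{eq:D}.
\end{theorem}

\begin{corollary}\label{cor:main}
There is an absolute constant $C$ such that every $(\delta,1)$-code of length $n\geq16$ and dimension $d\geq1$ over a field of characteristic zero satisfies \eqref{eq:intro}. In particular, for each $\delta>0$ there is $c_\delta>0$ such that, for all sufficiently large $d$,
\[
n\;\geq\;\exp\left(c_\delta\,\frac{(\log d)^{3/2}}{\log\log d}\right).
\]
\end{corollary}

\noindent\textbf{Remark.} $(i)$ We do not assume that the subspaces are distinct, that the coefficients in the dependencies are bounded, or that a pair of indices occurs in few triples. $(ii)$ The dimension $D$ does not compound from one round to the next. Proposition~\ref{prop:split} uses only the subspaces $U_\Pi$, whose dimension grows linearly in $r$, while the larger subspaces $E_\Pi$ are used only to count the choices of $b$ in Proposition~\ref{prop:extend}.

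\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
[Reducing to $\C$]: Choose a basis for each subspace of the code. The coordinates of these vectors generate a finitely generated field of characteristic zero, and such a field embeds in $\C$. The embedding preserves ranks of matrices, so it preserves $d$ and all the inclusions in Definition~\ref{def:code}. We may therefore work over $\C$. We may also assume that $d\geq72s/\delta$, as the bound is immediate otherwise. Hence Proposition~\ref{prop:reduce} applies.

[Initialization]: For each $i\in\cn$ take the bundle of order $0$ that consists of the single pair $(i,\emptyset)$, with subspace $V_i$. These bundles are thin because $s\leq D$. They form an ample family $\cf_0$ with $|\cf_0|\leq n$.

[Applying Propositions~\ref{prop:extend} and~\ref{prop:split}]: Let $0\leq r<R$, and let $\cf_r$ be an ample family of thin bundles of order $r$. Applying the two propositions in turn gives an ample family $\cf_{r+1}$ of thin bundles of order $r+1$ with
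\[
|\cf_{r+1}|\leq Kn\,|\cf_r|,\qquad\text{where } K=\frac{36sD}{d}\,n^{2/R}\,(8/\delta)^{2R+2}.
\]

[Conclusion]: As $|\cn|\geq\delta n$ and $\cf_R$ is ample, some index has degree at least $m_R$ in $\cf_R$. Therefore
\[
(\delta n/8)^R\leq|\cf_R|\leq n\,(Kn)^R .
\]
Taking $R$-th roots gives $\delta/8\leq n^{1/R}K$, which is the stated inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Each $M_i$ is nonempty, so we may assume that $1/n\leq\delta\leq1/3$. Put $\ell=\log n$ and
\[
\rho=\min\Big\{\big(\ell/(\log\ell)^2\big)^{1/3},\ \big(\ell/\log(1/\delta)\big)^{1/2}\Big\},\qquad R=\lceil\rho\rceil .
\]
For $n\geq16$ we have $\log\ell\geq1$ and $\rho\geq1$. Hence $\rho\leq R\leq2\rho$ and $\log(R+1)=O(\log\ell)$. Theorem~\ref{thm:main} with $s=1$ gives
\[
\log d=O\big(\ell/R+R^2(\log\ell)^2+R\log(1/\delta)\big),
\]
and each term on the right is $O\big((\ell\log\ell)^{2/3}+\sqrt{\ell\log(1/\delta)}\big)$. This proves \eqref{eq:intro}. For fixed $\delta$ it follows that $\ell\log\ell\geq c\,(\log d)^{3/2}$ for some $c>0$ depending only on $\delta$. Either $\ell\geq(\log d)^{3/2}$ or $\log\ell\leq\frac32\log\log d$, and the second assertion follows in both cases.
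\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that three-query linear locally correctable codes in characteristic zero have superpolynomial length. The proof reduces the problem to relations among three subspaces, and it treats each such relation in a normal form adapted to it. Several stronger statements remain out of reach of this argument.

\subsection{Quantitative questions}
We know of no real three-query code with fixed $\delta$ and unbounded dimension, and we have not proved that $d$ is bounded, or even that it is polylogarithmic in $n$. The exponent $2/3$ has a specific source. A chain of length $R$ has about $n^R$ descriptions, so the loss in Proposition~\ref{prop:rich} is $n^{O(\gamma R)}$, and this loss is incurred in each of $R$ rounds. We are led to take $\gamma$ of order $R^{-2}$, and then $\log D$ is of order $R^2$ up to logarithmic factors. It would be of interest to share this loss among the rounds.

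\subsection{More queries and other fields}
With four queries, the same construction produces relations involving three decoding subspaces in place of two. We do not have an analog of Proposition~\ref{prop:rich} for such relations. Our argument also uses the fact that a queried symbol can itself be corrected, so it does not give a bound for three-query locally \emph{decodable} codes. Finally, Proposition~\ref{prop:normalize} depends on a positive-definite inner product. A substitute for it would be needed to obtain bounds that hold uniformly over all finite fields.

\appendix
\section*{Appendix}

\section{Proof of Proposition \ref{prop:normalize}}\label{apx:normalize}

We first remove a subspace that carries excess weight, and we then obtain the scaling by minimizing a regularized capacity.

\begin{proof}[Proof of Proposition \ref{prop:normalize}]
[Choosing the kernel]: Let $W\subseteq V$ maximize $\sum_x\mu_x\dim(U_x\cap W)-\lambda\dim W$. The maximum exists because this expression takes finitely many values. It is nonnegative, which gives the stated bound on $\dim W$. For $W'\supseteq W$, the image of $U_x$ in $V/W$ meets $W'/W$ in a subspace of dimension $\dim(U_x\cap W')-\dim(U_x\cap W)$. Identify $V/W$ with $\C^h$ and replace each $U_x$ by its image. The maximality of $W$ then gives
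\begin{equation}\label{eq:stable}
\sum_x\mu_x\dim(U_x\cap Y)\leq\lambda\dim Y\qquad\text{for every subspace }Y\subseteq\C^h .
\end{equation}
We may assume that $h\geq1$, and we omit the subspaces that have become zero.

[Existence of a minimizer]: Let the columns of $B_x$ be a basis of $U_x$. For $G\succ0$ define
\[
\Phi(G)=\sum_x\mu_x\log\det(B_x^*GB_x)-2\lambda\log\det G+\tr(G).
\]
Take a minimizing sequence $G_t=Q_t\,\mathrm{diag}(g_1,\dots,g_h)\,Q_t^*$, where $Q_t$ is unitary and the eigenvalues $g_1\leq\dots\leq g_h$ depend on $t$. Passing to a subsequence, assume that $Q_t\to Q$. Let $Y_k$ be the span of the first $k$ columns of $Q$, and let
\[
S_x=\{k\in[h]:\dim(U_x\cap Y_k)>\dim(U_x\cap Y_{k-1})\}.
\]
In the coordinates given by $Q$, the space $U_x$ has a basis indexed by $k\in S_x$ in which the vector indexed by $k$ has its last nonzero entry in position $k$. Hence the minor of $Q^*B_x$ on the rows $S_x$ is nonzero. The same minor of $Q_t^*B_x$ is bounded away from zero for large $t$, and the Cauchy--Binet formula gives
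\[
\log\det(B_x^*G_tB_x)\geq\sum_{k\in S_x}\log g_k-O(1),
\]
where the error term is independent of $t$. Put $c_k=\sum_{x:\,k\in S_x}\mu_x$ and $C_k=c_1+\dots+c_k$. By \eqref{eq:stable} we have $0\leq C_k\leq\lambda k$. Summation by parts yields
\begin{align*}
\sum_{k=1}^h(c_k-\lambda)\log g_k&=\sum_{k=1}^{h-1}(C_k-\lambda k)(\log g_k-\log g_{k+1})+(C_h-\lambda h)\log g_h\\
&\geq-\lambda h\max\{\log g_h,0\}.
\end{align*}
Consequently
\[
\Phi(G_t)\geq\sum_{k=1}^h(g_k-\lambda\log g_k)-\lambda h\max\{\log g_h,0\}-O(1).
\]
As $\Phi(G_t)$ is bounded above, the eigenvalues stay bounded away from $0$ and $\infty$. Thus $\Phi$ attains its minimum at some $G\succ0$.

[First-order condition]: For Hermitian $H$, the derivative of $\Phi(G^{1/2}(I+\epsilon H)G^{1/2})$ vanishes at $\epsilon=0$. The matrix $G^{1/2}B_x(B_x^*GB_x)^{-1}B_x^*G^{1/2}$ is the orthogonal projection onto $G^{1/2}U_x$, so this condition reads
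\[
\sum_x\mu_xP_{G^{1/2}U_x}=2\lambda I-G\preceq2\lambda I .
\]
We take $N$ to be the quotient map followed by $G^{1/2}$.
\end{proof}

\section{Proof of Proposition \ref{prop:rich}}\label{apx:rich}

The proof requires two preliminary results. The first converts an inclusion of subspaces into a correlation.

\begin{lemma}\label{lem:angle}
Let $E_1,E_2,E_3$ be subspaces of $\C^h$ with $\{0\}\neq E_1\subseteq E_2+E_3$. Then $\tr(P_{E_j}P_{E_l})\geq1/4$ for some $j\neq l$.
\end{lemma}

\begin{proof}
Let $\theta=\max_{j\neq l}\|P_{E_j}P_{E_l}\|_{\mathrm{op}}$. Choose a unit vector $w\in E_1$, write $w=u_2+u_3$ with $u_j\in E_j$, and put $y=|u_2|+|u_3|$. Then $1=\langle w,u_2\rangle+\langle w,u_3\rangle\leq\theta y$, and
\[
1=|u_2+u_3|^2\geq(1-\theta)(|u_2|^2+|u_3|^2)\geq(1-\theta)y^2/2 .
\]
Hence $2\theta^2\geq1-\theta$, so $\theta\geq1/2$. The result follows because $\tr(P_{E_j}P_{E_l})=\|P_{E_j}P_{E_l}\|_F^2$.
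\end{proof}

The second shows that a hypercontractive pair of random variables cannot support such a correlation once the subspaces are normalized. In the remainder of the appendix we set
\[
p=\frac2{1+\gamma},\qquad k=\left\lceil\frac{\log\log L}{2\gamma}\right\rceil .
\]

\begin{lemma}\label{lem:corr}
Let $X$ and $Y$ be jointly distributed random variables, each taking at most $L$ values, such that
\begin{equation}\label{eq:hyper}
\E[f(X)g(Y)]\leq\big(\E f(X)^p\big)^{1/p}\big(\E g(Y)^p\big)^{1/p}\qquad\text{for all }f,g\geq0 .
\end{equation}
Let $P_x$ and $Q_y$ be orthogonal projections on $\C^h$ of rank at most $\sigma$, with $\E P_X\preceq\eta I$ and $\E Q_Y\preceq\eta I$. Then for every $\tau>0$,
\[
\E\,\tr(P_XQ_Y)\leq\sigma\big(\tau+e\,\eta\,\tau^{-2k}\big).
\]
\end{lemma}

\begin{proof}
Discard values of probability zero, and let $\nu$ be the law of $Y$. Define the operator $\sft$ by $(\sft g)(x)=\E[g(Y)\mid X=x]$. Its singular values $s_1,s_2,\dots$ as a map between $L_2$ spaces lie in $[0,1]$.

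[Counting large singular values]: Both $\sft$ and $\sft^*$ are contractions on $L_1$. By \eqref{eq:hyper} and positivity, both are also contractions from $L_p$ to $L_{p'}$, where $1/p=(1+\gamma)/2$ and $1/p'=(1-\gamma)/2$. Write $\|\cdot\|_{[\beta]}$ for the norm in $L_{1/(1-\beta)}$. This norm is nondecreasing in $\beta$, and $\beta=1/2$ gives $L_2$. Put $\kappa=(1+\gamma)/(1-\gamma)\geq e^{2\gamma}$. The Riesz--Thorin theorem gives $\|\sft g\|_{[\kappa\beta]}\leq\|g\|_{[\beta]}$ for $0\leq\beta\leq(1-\gamma)/2$. At the right endpoint $\kappa\beta>1/2$, so by monotonicity
\[
\|\sft g\|_{[\min\{\kappa\beta,1/2\}]}\leq\|g\|_{[\beta]}\qquad\text{for all }0\leq\beta\leq1/2 .
\]
The same holds for $\sft^*$.

Take $\beta=1/(2\log L)\leq1/2$, so that $\kappa^k\beta\geq1/2$. Let $\mathsf S=\cdots\sft\sft^*\sft$ be the alternating product with $k$ factors. Then $\|\mathsf Sg\|_{L_2}\leq\|g\|_{[\beta]}$. We compute the Hilbert--Schmidt norm of $\mathsf S$ in the orthonormal basis $\{\mathbf 1_y/\sqrt{\nu(y)}\}$, using $\|\mathbf 1_y\|_{[\beta]}=\nu(y)^{1-\beta}$ and then concavity:
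\[
\sum_ls_l^{2k}=\sum_y\frac{\|\mathsf S\mathbf 1_y\|_{L_2}^2}{\nu(y)}\leq\sum_y\nu(y)^{1-2\beta}\leq L^{2\beta}=e .
\]
Hence at most $e\,\tau^{-2k}$ singular values exceed $\tau$.

[Bounding the correlation]: Let $\phi_l$ and $\psi_l$ be real orthonormal singular functions of $\sft$, and put $F_l=\E[\phi_l(X)P_X]$ and $G_l=\E[\psi_l(Y)Q_Y]$. Expanding in an orthonormal basis of Hermitian matrices, we have
\[
\E\,\tr(P_XQ_Y)=\sum_ls_l\,\tr(F_lG_l)\leq\frac12\sum_ls_l\big(\|F_l\|_F^2+\|G_l\|_F^2\big).
\]
Bessel's inequality gives $\sum_l\|F_l\|_F^2\leq\E\|P_X\|_F^2\leq\sigma$. Next let $X'$ be an independent copy of $X$. As $\tr(P_XP_{X'})$ is nonnegative and symmetric,
\[
\|F_l\|_F^2=\E\big[\phi_l(X)\phi_l(X')\,\tr(P_XP_{X'})\big]\leq\E\big[\phi_l(X)^2\,\tr(P_X\,\E P_{X'})\big]\leq\sigma\eta .
\]
The same bounds hold for the $G_l$'s. The terms with $s_l\leq\tau$ therefore contribute at most $\tau\sigma$, and the others contribute at most $e\,\tau^{-2k}\sigma\eta$.
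\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rich}]
[Choosing the weights]: Let $\Lambda$ be the maximum of
\[
\sum_{(x_1,x_2,x_3)\in\Omega}f_1(x_1)f_2(x_2)f_3(x_3)
\]
over nonnegative functions $f_j$ on $X_j$ with $\sum_xf_j(x)^p=1$. Constant functions give
\begin{equation}\label{eq:Lambda}
\Lambda^2\geq\frac{|\Omega|^2}{(|X_1||X_2||X_3|)^{1+\gamma}} .
\end{equation}
Fix a maximizer $(f_1,f_2,f_3)$, and draw $(x_1,x_2,x_3)\in\Omega$ with probability $f_1(x_1)f_2(x_2)f_3(x_3)/\Lambda$. For nonnegative functions $g_j$, the definition of $\Lambda$ applied to the products $f_jg_j$ shows that
\begin{equation}\label{eq:BL}
\E\big[g_1(x_1)g_2(x_2)g_3(x_3)\big]\leq\prod_{j=1}^3\Big(\sum_{x\in X_j}f_j(x)^pg_j(x)^p\Big)^{1/p}.
\end{equation}
Equality holds at $g_1=g_2=g_3=1$. Differentiating with respect to $g_j$ at this point shows that the law of $x_j$ is $f_j^p$. Setting one of the $g_j$'s equal to $1$ in \eqref{eq:BL}, we find that each pair of coordinates satisfies \eqref{eq:hyper}.

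[Applying Proposition~\ref{prop:normalize}]: Put $\tau=1/(50\sigma)$ and $\lambda=\tau^{2k}/(300\sigma)$. Apply Proposition~\ref{prop:normalize} to all the subspaces $U_x$, with weight $f_j(x)^p$ for $x\in X_j$. The kernel $W$ of the resulting map $N$ satisfies
\[
\dim W\leq\frac{3\sigma}\lambda=900\sigma^2(50\sigma)^{2k}\leq(50\sigma)^{2k+2}\leq(50\sigma)^{4+(\log\log L)/\gamma}.
\]
Writing $P_x=P_{N(U_x)}$, we also have $\E P_{x_j}\preceq2\lambda I$ for each $j$.

[Applying Lemmas~\ref{lem:angle} and~\ref{lem:corr}]: Lemma~\ref{lem:corr} with $\eta=2\lambda$ gives, for all $j\neq l$,
\[
\E\,\tr(P_{x_j}P_{x_l})\leq\frac1{50}+\frac{2e}{300}<\frac1{24}.
\]
If $U_{x_1}\not\subseteq W$, then $\{0\}\neq N(U_{x_1})\subseteq N(U_{x_2})+N(U_{x_3})$ by $(i)$. In that event Lemma~\ref{lem:angle} gives $\sum_{j<l}\tr(P_{x_j}P_{x_l})\geq1/4$. This sum is nonnegative and has expectation less than $1/8$. Hence $U_{x_1}\subseteq W$ with probability at least $1/2$.

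[Conclusion]: Let $\Omega_W$ be the set of triples in $\Omega$ with $U_{x_1}\subseteq W$, and let $m$ be the largest number of triples in $\Omega_W$ that share a third coordinate. As $p\leq2$, we have $\sum_xf_j(x)^2\leq1$ for each $j$. By the Cauchy--Schwarz inequality and $(ii)$,
\[
\frac\Lambda2\leq\sum_{\Omega_W}f_1(x_1)f_2(x_2)f_3(x_3)\leq\Big(\sum_{\Omega}f_1(x_1)^2f_2(x_2)^2\Big)^{1/2}\Big(\sum_{\Omega_W}f_3(x_3)^2\Big)^{1/2}\leq\sqrt m .
\]
Thus $m\geq\Lambda^2/4$, and the result follows from \eqref{eq:Lambda}.
\end{proof}

\end{document}
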